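# The basins of attraction of spherical designs: designs of optimal size in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bondarenko, Radchenko and Viazovska proved that the sphere $S^d$ carries $t$-designs with $O(t^d)$ points, which is the optimal order. Their proof is topological and leaves open whether such designs can be computed efficiently. We show that they can. For fixed $d$, projected gradient descent from an explicit grid converges geometrically to a well-separated $t$-design with $O(t^d)$ points. It reaches accuracy $\varepsilon$ in time polynomial in $t$ and $\log(1/\varepsilon)$. We also give a deterministic algorithm whose running time is polynomial in the number $M$ of design equations, uniformly in $d$ and $t$. It uses $O((M/d)\log M)$ points, within a logarithm of the parameter count. Both results rest on an explicit basin of attraction, obtained from a restricted isometry property on tangent directions.

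**Keywords:** spherical designs, non-convex methods, basin of attraction, restricted isometry property, polynomial-time construction.

## 1. Introduction

Let $\sigma$ be the uniform probability measure on $S^d\subset\mathbb R^{d+1}$, with $d\ge1$. For $t\geq 1$, let $V$ be the space of real polynomials of degree at most $t$ on $S^d$ with mean zero, and let $M=\dim V$. Points $x_1,\dots,x_N$, possibly repeated, form a *$t$-design* if

$$\frac1N\sum_{j=1}^N f(x_j)=0\qquad\text{for all } f\in V. \tag{1}$$

This is a system of $M$ equations in $Nd$ unknowns. For fixed $d$, we have $M\asymp t^d$, and every design has at least $c_dt^d$ points [2]. Designs with $O(t^d)$ points exist [5], as conjectured by Korevaar and Meyers [4]. We address the constructive version of this conjecture.

> Can a $t$-design with $O(t^d)$ points be computed in time polynomial in $t$?

The coordinates of a design are in general irrational. To *compute a design* will mean: given $\varepsilon>0$, output points $\hat x_1,\dots,\hat x_N$ such that some **exact** design satisfies $\max_j|x_j-\hat x_j|\le\varepsilon$. Time is counted in bit operations.

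### 1.1 Parametrization of the configurations

We equip $V$ with the inner product $\langle f,f'\rangle=\int\nabla f\cdot\nabla f'\,d\sigma$ and the associated norm $\|\cdot\|$. Let $\Psi(x)\in V$ represent evaluation at $x$, so that $f(x)=\langle f,\Psi(x)\rangle$. The designs are the zeros of

$$g(x)=\|F(x)\|^2,\qquad F(x)=\frac1N\sum_{j=1}^N\Psi(x_j). \tag{2}$$

Minimizing $g$ is an off-the-grid inverse problem: we fit $N$ equal spikes to $M$ linear measurements of $\sigma$.

Around a configuration $z\in(S^d)^N$, we use the parameters $\theta_j\in z_j^\perp$ and set

$$x_j=\pi(z_j+\theta_j),\qquad \pi(y)=y/|y|,\qquad \|\theta\|^2=\frac1N\sum_j|\theta_j|^2 .$$

We write $F(\theta)$ and $g(\theta)$ for the parametrized maps, and

$$\Lambda_r(z)=\{\theta:\ |\theta_j|\le r\text{ for all }j\}.$$

### 1.2 Basin of attraction and descent algorithm

Given a compact convex set $\Lambda$ of parameters and $L>0$, we consider the projected gradient descent

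$$\theta^{k+1}=\operatorname{proj}_\Lambda\big(\theta^k-L^{-1}\nabla g(\theta^k)\big). \tag{3}$$

**Definition 1.1 (Basin of attraction).** The set $\Lambda$ is a *basin of attraction* if, for some $L$, the sequence (3) converges to a zero of $g$ from every $\theta^0\in\Lambda$.

Our method comes from Traonmilin, Aujol and Leclaire [1]. They split the Hessian of a functional such as (2) into two terms. The first is controlled by a restricted isometry property (RIP) on tangent directions, and the second is a curvature term proportional to the residual. They observe that when minimizers are not isolated, convexity on a whole neighborhood is unnecessary. The descent only needs

$$\langle\nabla g(\theta),\theta-\tilde\theta\rangle\ge g(\theta)-g(\tilde\theta) \tag{4}$$

for one target $\tilde\theta$, the closest parameter equivalent to the minimizer.

Two changes are needed for designs. First, there are more unknowns than equations, so the RIP must be imposed on the adjoint of the differential. Second, we do not assume that a design exists nearby. We obtain $\tilde\theta$ from the linearized problem, and existence becomes part of the conclusion.

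### 1.3 Related work

Designs of every strength exist by [3]. Product constructions reduce the problem to one-dimensional quadratures and give $O(t^{(d^2+d)/2})$ points [4]. The closed-form designs of [9] are far from the optimal size. The optimal order was reached in [5] by Brouwer degree, and with well-separated points in [6]. The recent bound of $54t^2$ points on $S^2$ also relies on degree theory [7]. None of these optimal-order proofs comes with a bound on computation time.

In practice, designs are computed by minimizing functionals like (2), with great success [10, 11, 13]. Interval arithmetic certifies such computations on $S^2$ for $t\le100$ [12]. Sloan and Womersley [10] show that a stationary point with small mesh norm is a design, but they do not show that an algorithm reaches such a point. To our knowledge, no polynomial-time construction of size $O(t^d)$ was known for any $d\geq2$.

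When $d$ and $t$ both grow, Kane's general theorem [8] gives designs of size $O(M^2)$, again by a topological argument. For fixed $t$, there are designs with $O_t(d^{t-1})$ points [14], and smaller ones for some low strengths [15].

Besides [1], we borrow the following ideas.

- Moving each point along the normalized gradient of a polynomial, and controlling the result by an $L^1$ sampling inequality on an equal-area partition, comes from [5].
- The walk of Section 4 is modeled on walks with controlled covariance in discrepancy theory [16].
- Lemma 4.2 is a block version of a construction in [17].
- The potential of Section 4 follows the use of Lieb's theorem [18] in matrix concentration [19]. It serves as a pessimistic estimator, as in [20].

### 1.4 Contributions

- We give conditions for an explicit basin of attraction in an underdetermined least-squares problem, without assuming that a solution exists (Theorem 2.2).
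- We answer the question above. For each fixed $d$, the descent (3) computes a well-separated $t$-design with $O(t^d)$ points in time polynomial in $t$ and $\log(1/\varepsilon)$ (Theorem 3.3).
- For all $d$ and $t$, and every $N\ge C(M/d)\log M$, we compute an $N$-point design deterministically in time polynomial in $N$, $M$ and $\log(1/\varepsilon)$ (Theorem 4.4). The constant $C$ and the exponent are absolute.

## 2. Explicit basins of attraction

### 2.1 Definitions

Let $n=d(d+1)/2$, and let $E_1,\dots,E_n$ be the matrices $e_ie_l^T-e_le_i^T$ with $i<l$. They act on functions by $E_af(x)=\frac{d}{ds}f(e^{sE_a}x)|_{s=0}$, and

$$\sum_a(E_af)^2=|\nabla f|^2,\qquad \sum_aE_a^2=\Delta .$$

Rotations act orthogonally on $V$. Hence $\Psi(e^{sE_a}x)=e^{sT_a}\Psi(x)$ for skew-symmetric operators $T_a$ on $V$. These satisfy $\|T_a\|\le t$ and $\sum_aT_a^2=\Delta|_V\preceq-I$.

Let $J(x):\mathbb R^n\to V$ have columns $T_a\Psi(x)$. Set

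$$B(x)=J(x)J(x)^T,\qquad b=M/d\ \ (\ge1).$$

Thus $\langle f,B(x)f\rangle=|\nabla f(x)|^2$.

**Lemma 2.1.** We have $\int B\,d\sigma=I$ and $0\preceq B(x)\preceq bI$. For $f\in V$,

$$\|\nabla f\|_\infty\le\sqrt b\,\|f\|,\qquad \|\nabla^2f\|_\infty\le t\sqrt b\,\|f\|,\qquad \|\nabla f\|_1\ge\|f\|/\sqrt b .$$

*Proof.* See Section 6.2.

### 2.2 Gradient and Hessian of the objective function

Along any curve with derivative denoted by $\partial_u$,

$$\partial_ug=2\langle F,\partial_uF\rangle,\qquad \partial_u^2g=2\|\partial_uF\|^2+2\langle F,\partial_u^2F\rangle. \tag{5}$$

The residual $F(\theta)$ is itself a polynomial in $V$. We therefore control the derivatives of $F$ by testing them against an arbitrary $f\in V$. For a configuration $z$, define

$$a(f)=\frac1N\sum_j|\nabla f(z_j)|,\qquad H_j(f,r)=\sup_{\operatorname{dist}(y,z_j)\le r}\big(\|\nabla^2f(y)\|+|\nabla f(y)|\big).$$

### 2.3 Control of the descent with the restricted isometry property

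The following theorem is not specific to the sphere.

**Theorem 2.2.** *Framework hypotheses.* Let $\Lambda=-\Lambda$ be a compact convex subset of the centered ball of radius $r$ in a Euclidean space. Let $F$ be a $C^2$ map from a neighborhood of $\Lambda$ to a Euclidean space $V\neq\{0\}$, with $\|\partial_uF\|\le\beta\|u\|$ on $\Lambda$. Set

$$g=\|F\|^2,\qquad S(f)=\max_{u\in\Lambda}\langle f,\partial_uF(0)\rangle.$$

*Specific hypotheses.* Suppose that for some $\gamma>0$ and all $f\in V$:

1. $S(f)\ge\gamma\|f\|$ (lower RIP on tangent directions);
2. $|\langle f,\partial_u\partial_vF(\theta)\rangle|\le S(f)/6$ for all $\theta,u,v\in\Lambda$ (small curvature);
3. $\langle f,F(0)\rangle\le S(f)/2$ (small initial residual).

Then the following statements hold.

**(a)** Every $\theta\in\Lambda$ satisfies $\sqrt{g(\theta)}\le2r\beta$, and there is $\tilde\theta\in\Lambda$ such that

$$\langle\nabla g(\theta),\theta-\tilde\theta\rangle\ge2g(\theta)+\frac\gamma2\sqrt{g(\theta)}. \tag{6}$$

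**(b)** Let $L\ge2\beta^2$ satisfy $\partial_u^2g\le L\|u\|^2$ on $\Lambda$, and set $q=\gamma^2/(32Lr^2)$. From every $\theta^0\in\Lambda$, the sequence (3) converges to a zero $\theta^\infty$ of $g$, and

$$g(\theta^{k+1})\le(1-q)g(\theta^k),\qquad \|\theta^k-\theta^\infty\|\le\frac{2\sqrt{g(\theta^k)}}{\beta q}.$$

*Proof.* See Section 6.2.

Inequality (6) replaces (4), and its last term yields the geometric rate. For designs, the theorem takes the following form.

**Corollary 2.3.** Let $z\in(S^d)^N$ and $0<r\le1/(8t)$. Suppose that for all $f\in V$,

$$a(f)\ge\frac{\|f\|}{2\sqrt b},\qquad \frac rN\sum_jH_j(f,r)\le\frac{a(f)}6,\qquad \frac1N\sum_jf(z_j)\le\frac{r\,a(f)}2. \tag{7}$$

Then $\Lambda_r(z)$ is a basin of attraction, with $L=3b$. After $O(b^2\log(2Nb/\varepsilon))$ iterations, every point is within $\varepsilon$ of its position in the limiting design. It suffices to perform each iteration with error at most $c\,\varepsilon N^{-1/2}b^{-4}$, for an absolute constant $c>0$, to compute a design to accuracy $\varepsilon$.

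*Proof.* See Section 6.2.

The kernel $\langle\Psi(x),\Psi(y)\rangle$ is an explicit polynomial of degree $t$ in $x\cdot y$. One iteration therefore costs $O(N^2(t+d))$ arithmetic operations.

## 3. Application: designs of optimal size in fixed dimension

Let $Q_1,\dots,Q_N$ be a partition of $S^d$ into sets of measure $1/N$. Suppose that $Q_j$ lies within distance $h$ of $z_j$. Let $c_j=N\int_{Q_j}x\,d\sigma$, and let $\delta$ be the largest norm of the projection of $c_j$ onto $z_j^\perp$. We always have $\delta\le h$. Set $K=15n^2$.

The relevant RIP is an $\ell^1$ inequality. Similar estimates appear in [5].

**Lemma 3.1.** If $h\le1/(2Kt)$, then for all $f\in V$,

$$\frac1N\sum_jH_j\Big(f,\frac1{nt}\Big)\le Kt\,\|\nabla f\|_1,\qquad a(f)\ge\frac12\|\nabla f\|_1 .$$

**Theorem 3.2.** If

$$2\delta+4Kth^2\le r\le\frac1{12Kt}, \tag{8}$$

then the hypotheses of Corollary 2.3 hold. In particular, $\Lambda_r(z)$ is a basin of attraction.

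We apply this to a grid on the boundary of the cube, projected onto the sphere.

**Theorem 3.3.** Fix $d\ge1$. There are constants $C_d,c_d>0$ and a deterministic algorithm with the following property. Given integers $t\ge1$ and $m\ge C_dt$, it computes a $t$-design on $S^d$ with

$$N=2(d+1)m^d$$

points, whose pairwise distances are at least $c_dN^{-1/d}$. Its running time is polynomial in $m$ and $\log(1/\varepsilon)$.

*Proofs.* See Section 6.3.

With $m=\lceil C_dt\rceil$, both the size and the separation have optimal order.

**Remark 3.4 (Other starting points).** Condition (8) holds with $r=1/(12Kt)$ whenever $h\le1/(36Kt)$. The algorithm does not need to know the partition. For any $N\ge C_d't^d$, one may start from one arbitrary point in each cell of an equal-area partition of diameter $O(N^{-1/d})$, such as that of [21].

**Remark 3.5 (Other weights).** Hypotheses 2 and 3 of Theorem 2.2 involve only the quantities $N^{-1}\sum_jf(x_j)$, and not the norm on $V$. Hence $\Lambda_r(z)$ remains a basin of attraction if the harmonic degrees are given any positive weights, as in [10]. Only the step size and the rate change.

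## 4. From fixed to growing dimension: reaching the basin of attraction

A partition of small diameter is too expensive when $d$ grows. We now use an $\ell^2$ RIP, expressed through

$$\Gamma(x)=\frac1N\sum_jB(x_j).$$

The condition $\Gamma(x)\succeq\frac12I$ says that $N^{-1}\sum_j|\nabla f(x_j)|^2\ge\frac12\|f\|^2$ for all $f\in V$.

**Lemma 4.1.** If $\Gamma(z)\succeq\frac12I$ and $\sqrt{g(z)}\le(96\,t\,b^{3/2})^{-1}$, then Corollary 2.3 applies with $r=1/(24tb)$.

We must therefore make $g$ polynomially small while preserving the RIP. To do so, we use the indeterminacy of the parametrization. In directions where $\partial_uF=0$, the first term of the Hessian (5) vanishes. We choose such directions so that the second term is negative on average.

For $u=(u_{ja})\in\mathbb R^{Nn}$, let $x(s,u)$ be the configuration with points

$$\exp\Big(s\sum_au_{ja}E_a\Big)x_j .$$

In this section, $\partial_u$ and $\partial_u^2$ are derivatives along this curve at $s=0$. A family $u^1,\dots,u^{Nn}$ is called *admissible* if the matrix $U=\sum_\alpha u^\alpha(u^\alpha)^T$ satisfies $U\preceq2I$ and all its $n\times n$ diagonal blocks are the identity. The canonical basis is admissible.

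**Lemma 4.2.** Suppose that $N\ge16b$ and $\Gamma(x)\succeq\frac12I$. There is an explicit admissible family with $\partial_{u^\alpha}F(x)=0$ for all $\alpha$. For this family,

$$\sum_\alpha\partial_{u^\alpha}^2g(x)\le-2g(x).$$

To keep track of the RIP, let $P_\tau=e^{\tau\Delta}$ be the heat semigroup, acting entrywise on $B$. Set

$$R_\tau(y)=I-\frac{P_\tau B(y)}{10b},\qquad \Theta_\tau(x)=\operatorname{tr}\exp\Big(\frac12\sum_j\log R_\tau(x_j)\Big).$$

By Lemma 2.1, $\frac9{10}I\preceq R_\tau\preceq I$.

**Lemma 4.3.** For every configuration and every admissible family,

$$\sum_\alpha\partial^2_{u^\alpha}\Theta_\tau\le\partial_\tau\Theta_\tau .$$

We can now describe the initialization. For a large absolute integer $c_0$, set

$$\tau_*=\lceil\log(400\,tM^2)\rceil,\qquad p=(NM)^{c_0},\qquad \eta=\tau_*/p,\qquad s_0=\sqrt{2Nn\eta}.$$

For $0\le k\le2p$, define

$$W_k(x)=e^{N/(36b)}\sum_{i=\max(k,p)}^{2p}\Theta_{(i-k)\eta}(x)+G_k(x),$$

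where $G_k=1/8$ for $k<p$, and $G_k(x)=e^{2(k-p)\eta}g(x)/(8M)$ for $k\ge p$.

**Algorithm.**

1. Start from any configuration $x^0$, for instance with all points equal.
2. For $k=0,\dots,2p-1$, choose an admissible family: the canonical basis if $k<p$, and the family of Lemma 4.2 at $x^k$ otherwise. Let $x^{k+1}$ minimize $W_{k+1}$ among the $2Nn$ configurations $x^k(\pm s_0,u^\alpha)$.
3. Run (3) on $\Lambda_r(x^{2p})$, with $r=1/(24tb)$ and $L=3b$.

**Theorem 4.4.** There is an absolute constant $C$ such that, for all $d,t\ge1$ and all

$$N\ge C\,\frac Md\,\log M,$$

this algorithm is well defined and computes an $N$-point $t$-design on $S^d$. Its running time is bounded by a polynomial in $N$, $M$ and $\log(1/\varepsilon)$ that does not depend on $d$ or $t$.

*Proofs.* See Section 6.4.

## 5. Conclusion

In every fixed dimension, well-separated spherical designs of optimal order can be computed in polynomial time by a first-order method. When the dimension grows, a deterministic initialization reaches a basin of attraction with a number of points within a logarithm of the parameter count.

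Several questions remain open.

- Can the factor $\log M$ in Theorem 4.4 be removed? We do not claim that the size in that theorem is optimal, and for fixed $t$ it is not [14, 15].
- Our constants and exponents are large. Can convergence be proved near $N=M/d$, where numerical computations succeed in low dimension?
- Does Theorem 3.3 remain true without the projection in (3)?

## 6. Annex

### 6.1 Summary of notations

- $V$, $M$: mean-zero polynomials of degree at most $t$, and the dimension of this space.
- $b=M/d$, $n=d(d+1)/2$, $K=15n^2$.
- $|\cdot|$: the usual Euclidean norm.
- $\|\cdot\|$: the norm of $V$, the normalized norm of a parameter, or the operator norm of a matrix.
- $\|\cdot\|_1$, $\|\cdot\|_\infty$: norms with respect to $\sigma$. $\|\cdot\|_{\mathrm F}$: the Frobenius norm.

We use two classical results.

**Bernstein's inequality [22].** A trigonometric polynomial $w$ of degree at most $t$ satisfies $\|w'\|\le t\|w\|$ in both $L^1$ and $L^\infty$.

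**Lieb's theorem [18].** For a fixed symmetric matrix $H$, the map $R\mapsto\operatorname{tr}\exp(H+\log R)$ is concave on positive definite matrices.

### 6.2 Proofs for Section 2

**Proof of Lemma 2.1.** The identity $\int B\,d\sigma=I$ restates the definition of the norm of $V$. The matrices $B(x)$ are orthogonally conjugate to each other, so $\operatorname{tr}B(x)=M$.

Their nonzero eigenvalues are those of the quadratic form $e\mapsto\|\partial_e\Psi(x)\|^2$ on $x^\perp$. This form is invariant under the orthogonal maps fixing $x$, so its $d$ eigenvalues all equal $M/d$. This proves $B\preceq bI$ and the first inequality.

On a great circle, the derivative of $f$ is a trigonometric polynomial of degree at most $t$. Bernstein's inequality gives the second bound. The third follows from $\|f\|^2\le\|\nabla f\|_\infty\|\nabla f\|_1$. ∎

**Proof of Theorem 2.2.**

*Convexity inequality.* Fix $\theta\in\Lambda$. Put $f=F(\theta)$, $S=S(f)$ and $\ell(\zeta)=\langle f,F(\zeta)\rangle$, with $f$ held fixed. Then $g(\theta)=\ell(\theta)$ and $\nabla g(\theta)=2\nabla\ell(\theta)$. By symmetry of $\Lambda$, there is $\tilde\theta\in\Lambda$ with $\partial_{\tilde\theta}\ell(0)=-S$.

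Taylor's formula on $[0,\theta]$ and hypotheses 2 and 3 give

$$\langle\nabla\ell(\theta),\theta\rangle\ge\ell(\theta)-\ell(0)-\frac S{12}\ge g(\theta)-\frac{7S}{12}.$$

Hypothesis 2 also gives

$$-\langle\nabla\ell(\theta),\tilde\theta\rangle\ge S-\frac S6 .$$

Adding these inequalities and multiplying by two,

$$\langle\nabla g(\theta),\theta-\tilde\theta\rangle\ge2g(\theta)+S/2.$$

Hypothesis 1 yields (6). Since $\|\nabla g\|\le2\beta\sqrt g$ and $\|\theta-\tilde\theta\|\le2r$, we also obtain $\sqrt g\le2r\beta$.

*Decrease of $g$.* The next iterate $\theta^+$ minimizes over $\Lambda$ the function

$$\zeta\mapsto g(\theta)+\langle\nabla g(\theta),\zeta-\theta\rangle+\frac L2\|\zeta-\theta\|^2,$$

which majorizes $g$ on $\Lambda$. Testing with $\zeta=\theta+s(\tilde\theta-\theta)$ for $s\in[0,1]$ gives

$$g(\theta^+)\le g(\theta)-\frac{s\gamma}2\sqrt{g(\theta)}+2Ls^2r^2.$$

Take $s=\gamma\sqrt{g(\theta)}/(8Lr^2)$. Hypothesis 1 implies $\gamma\le r\beta$, so $s\le\beta^2/(4L)\le1$. We obtain $g(\theta^+)\le(1-q)g(\theta)$.

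*Convergence of the iterates.* Each step has length at most $\|\nabla g\|/L\le\sqrt g/\beta$. These lengths are bounded by a geometric sequence of ratio $\sqrt{1-q}\le1-q/2$. Summing proves convergence and the distance bound. ∎

**Proof of Corollary 2.3.** Put $f_j(\theta_j)=f(\pi(z_j+\theta_j))$, so that $\nabla f_j(0)=\nabla f(z_j)$.

For $v\in z_j^\perp$, the line $s\mapsto z_j+\theta_j+sv$ is at some distance $\rho\ge1$ from the origin. Its image under $\pi$ is an arc of a great circle, with angle $\arctan(|v|(s-s_1)/\rho)$ for some $s_1$. The first two derivatives of this angle are bounded by $|v|$ and $|v|^2$. For $|\theta_j|\le r$, it follows that

$$|\nabla f_j(\theta_j)|\le\sqrt b\,\|f\|,\qquad \|\nabla^2f_j(\theta_j)\|\le H_j(f,r)\le2t\sqrt b\,\|f\|. \tag{9}$$

Since $\langle f,F(\theta)\rangle=N^{-1}\sum_jf_j(\theta_j)$, we may take $\beta=\sqrt b$. Moreover, $S(f)=r\,a(f)$, and for $\theta,u,v\in\Lambda_r(z)$,

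$$|\langle f,\partial_u\partial_vF(\theta)\rangle|\le\frac{r^2}N\sum_jH_j(f,r).$$

Thus (7) gives the three hypotheses of Theorem 2.2, with $\gamma=r/(2\sqrt b)$.

Part (a) gives $\sqrt g\le2r\sqrt b$. By (5) and (9),

$$\partial_u^2g\le\big(2b+4t\sqrt b\sqrt g\big)\|u\|^2\le(2b+8trb)\|u\|^2\le3b\|u\|^2 .$$

Part (b) therefore applies with $L=3b$ and $q=1/(384b^2)$. In particular, the descent started at any $\theta\in\Lambda_r(z)$ converges to a design $x^\infty$ with

$$\max_j|x_j(\theta)-x_j^\infty|\le768\sqrt N\,b^{3/2}\sqrt{g(\theta)}. \tag{10}$$

Since $g\le b$ on $\Lambda_r(z)$, the iteration count follows.

Finally, suppose that each iterate is perturbed by at most $\xi$ within $\Lambda_r(z)$. The function $\sqrt g$ is $\sqrt b$-Lipschitz, so

$$\sqrt{g(\theta^k)}\le(1-q)^{k/2}\sqrt{g(\theta^0)}+2\sqrt b\,\xi/q.$$

Together with (10), this proves the statement on precision. ∎

### 6.3 Proofs for Section 3

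**Proof of Lemma 3.1.** Let $w$ be a polynomial of degree at most $t$ on the sphere. Applying Bernstein's inequality to $s\mapsto w(e^{sE_a}x)$ and integrating in $x$ gives $\|E_aw\|_1\le t\|w\|_1$.

Set $\rho=2/(nt)$ and $w^*(x)=\sup_{\operatorname{dist}(x,y)\le\rho}|w(y)|$. Each such $y$ can be written as $\exp(\sum_ay_aE_a)x$ with $\sum_ay_a^2\le\rho^2$. The function $s\mapsto w(\exp(s\sum_ay_aE_a)x)$ is entire. Its Taylor series gives

$$w^*(x)\le\sum_{k\ge0}\frac{\rho^k}{k!}\sum_{a_1,\dots,a_k}|E_{a_1}\cdots E_{a_k}w(x)|.$$

Hence $\|w^*\|_1\le e^{n\rho t}\|w\|_1=e^2\|w\|_1$.

Writing unit-speed geodesics as rotation orbits in the same way, we have

$$\|\nabla^2f\|\le\sum_{a,c}|E_aE_cf|,\qquad |\nabla f|\le\sum_a|E_af|.$$

For $x\in Q_j$, the ball of radius $1/(nt)$ about $z_j$ lies within distance $\rho$ of $x$. Therefore

$$H_j\big(f,1/(nt)\big)\le\sum_{a,c}(E_aE_cf)^*(x)+\sum_a(E_af)^*(x).$$

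Integrate over $Q_j$ and sum over $j$. Since $\|E_af\|_1\le\|\nabla f\|_1$, the result is at most

$$e^2(n^2t+n)\|\nabla f\|_1\le Kt\|\nabla f\|_1.$$

On $Q_j$, we also have $|\nabla f(x)|\le|\nabla f(z_j)|+hH_j(f,1/(nt))$. Integration gives $a(f)\ge(1-Kth)\|\nabla f\|_1$, which proves the second inequality. ∎

**Proof of Theorem 3.2.** Condition (8) implies $h\le1/(2Kt)$, $r\le1/(nt)$ and $r\le1/(8t)$. Lemmas 2.1 and 3.1 give the first inequality of (7). The second follows from

$$\frac rN\sum_jH_j(f,r)\le rKt\|\nabla f\|_1\le\frac{\|\nabla f\|_1}{12}\le\frac{a(f)}6 .$$

For the third, write $x\in Q_j$ as $x=\cos\alpha\,z_j+\sin\alpha\,e$, where $e\perp z_j$ is a unit vector and $0\le\alpha\le h$. Taylor's formula on the geodesic, together with $|\alpha-\sin\alpha|\le\alpha^2/2$, gives

$$|f(x)-f(z_j)-\nabla f(z_j)\cdot x|\le h^2H_j(f,h).$$

Integrate over $Q_j$ and sum over $j$. Since $\int f\,d\sigma=0$ and $\nabla f(z_j)\in z_j^\perp$,

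$$\frac1N\sum_jf(z_j)\le\delta\,a(f)+h^2Kt\|\nabla f\|_1\le(\delta+2Kth^2)\,a(f)\le\frac{r\,a(f)}2 .\qquad∎$$

**Proof of Theorem 3.3.** Constants in this proof depend only on $d$.

*The partition.* Each of the $2(d+1)$ facets of $[-1,1]^{d+1}$ is a copy of $[-1,1]^d$. The pullback of $\sigma$ under $\pi$ has a density proportional to $(1+|y|^2)^{-(d+1)/2}$ on each facet.

Cut each facet along its first coordinate into $m$ slabs of equal measure. Cut each slab along the second coordinate into $m$ pieces of equal measure, and continue through all $d$ coordinates. This gives $N$ boxes of measure $1/N$. The density is bounded above and below, so all their sides lie between $c/m$ and $C/m$.

Let $Q_j$ be the image of the $j$-th box under $\pi$. Let $z_j$ be the image of a rational point of the facet within $m^{-2}$ of the center of that box.

*The basin.* The map $\pi$ is bi-Lipschitz on the boundary of the cube. Each center is at distance at least $c/(2m)$ from the boundary of its box. For large $m$, we thus have $h\le C/m$, and the $z_j$ are $c_*/m$-separated for some rational $c_*>0$.

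On a box, the density varies by a factor $1+O(1/m)$. Its barycenter is therefore within $O(m^{-2})$ of the center. The map $\pi$ is affine on the box up to an error $O(m^{-2})$. Hence $\delta\le\max_j|c_j-z_j|=O(m^{-2})$.

Take $r=c_*/(4m)$. Since $2\delta+4Kth^2=O(t/m^2)$, condition (8) holds for $m\ge C_dt$. By Theorem 3.2, the descent converges to a design. Its points lie within $r$ of the $z_j$, so they are $c_*/(2m)$-separated.

*Running time.* Each cut is found by bisection, with the measures evaluated by Riemann sums. The density is bounded above and below, and all sides are at least $c/m$. Errors in the integrals and in the previous cuts are therefore amplified by at most a polynomial in $m$. There are $d$ levels of cuts, so accuracy $m^{-C}$ suffices, and the $z_j$ are computed in polynomial time. Since $b=O(t^d)$, Corollary 2.3 bounds the remaining work. ∎

### 6.4 Proofs for Section 4

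**Proof of Lemma 4.1.** By Lemma 2.1,

$$\sqrt b\,\|f\|\,a(f)\ge\frac1N\sum_j|\nabla f(z_j)|^2\ge\frac12\|f\|^2.$$

This is the first inequality of (7). The other two follow from

$$rH_j(f,r)\le2rt\sqrt b\,\|f\|=\frac{\|f\|}{12\sqrt b},\qquad \langle f,F(z)\rangle\le\frac{\|f\|}{96\,t\,b^{3/2}}=\frac{r\|f\|}{4\sqrt b}.\qquad∎$$

In the next two proofs, we use the following identity. If a function $\varphi$ depends only on $x_j$, then for any admissible family,

$$\sum_\alpha\partial_{u^\alpha}^2\varphi=\sum_{a,c}U_{ja,jc}E_aE_c\varphi=\Delta\varphi. \tag{11}$$

**Proof of Lemma 4.2.** Let $\mathbf J=[J(x_1)\ \cdots\ J(x_N)]$. Then $\partial_uF=\mathbf Ju/N$ and $\mathbf J\mathbf J^T=N\Gamma(x)$. The orthogonal projection $\Pi=\mathbf J^T(N\Gamma)^{-1}\mathbf J$ has diagonal blocks satisfying

$$\|\Pi_{jj}\|\le2b/N\le1/8.$$

For a symmetric block-diagonal matrix $Z$, let $\mathcal T(Z)$ be the block-diagonal part of $(I-\Pi)Z(I-\Pi)$. Then

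$$\mathcal T(Z)_{jj}-Z_{jj}=-\Pi_{jj}Z_{jj}-Z_{jj}\Pi_{jj}+(\Pi Z\Pi)_{jj}.$$

Since $-\|Z\|\Pi\preceq\Pi Z\Pi\preceq\|Z\|\Pi$, we obtain $\|\mathcal T(Z)-Z\|\le\frac38\|Z\|$. By the Neumann series, $Z=\mathcal T^{-1}(I)$ exists and satisfies $\|Z-I\|\le3/5$.

Let the $u^\alpha$ be the columns of $(I-\Pi)Z^{1/2}$. They lie in $\ker\mathbf J$. The matrix $U=(I-\Pi)Z(I-\Pi)$ has identity diagonal blocks and satisfies $U\preceq\frac85I$, so the family is admissible.

By (11), $\sum_\alpha\partial^2_{u^\alpha}F=(\Delta|_V)F$. Equation (5) now gives

$$\sum_\alpha\partial_{u^\alpha}^2g=2\langle F,(\Delta|_V)F\rangle\le-2g.\qquad∎$$

**Proof of Lemma 4.3.** Write

$$R_j=R_\tau(x_j),\qquad R'_{ja}=(E_aR_\tau)(x_j),\qquad Y=\frac12\sum_j\log R_j,\qquad X_{ja}=D\log(R_j)[R'_{ja}].$$

Let $\mathcal Q$ be the Hessian of $\operatorname{tr}\exp$ at $Y$. This bilinear form is positive semidefinite. By the chain rule and (11),

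$$\sum_\alpha\partial^2_{u^\alpha}\Theta_\tau=\frac12\sum_j\operatorname{tr}\big(e^Y(\Delta\log R_\tau)(x_j)\big)+\frac14\sum_{j,a,l,c}U_{ja,lc}\,\mathcal Q(X_{ja},X_{lc}).$$

Since $U\preceq2I$, the last term is at most $\frac12\sum_{j,a}\mathcal Q(X_{ja},X_{ja})$. Since $\Delta R_\tau=\partial_\tau R_\tau$,

$$(\Delta\log R_\tau)(x_j)=\partial_\tau\log R_\tau(x_j)+\sum_aD^2\log(R_j)[R'_{ja},R'_{ja}].$$

Consequently,

$$\sum_\alpha\partial^2_{u^\alpha}\Theta_\tau-\partial_\tau\Theta_\tau\le\frac12\sum_{j,a}\Big\{\operatorname{tr}\big(e^YD^2\log(R_j)[R'_{ja},R'_{ja}]\big)+\mathcal Q(X_{ja},X_{ja})\Big\}.$$

The expression in braces is the second derivative at $0$ of

$$s\mapsto\operatorname{tr}\exp\big(Y-\log R_j+\log(R_j+sR'_{ja})\big).$$

It is nonpositive by Lieb's theorem. ∎

**Proof of Theorem 4.4.** We write $\mathrm{poly}$ for a bound of the form $(NM)^c$, where $c$ is absolute and independent of $c_0$. Note that $M\ge2$, $t\le M$, $d\le M$ and $e^{\tau_*}\le\mathrm{poly}$. Also,

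$$\|\Psi(y)\|^2\le\sum_a\|T_a\Psi(y)\|^2=M,$$

so $g\le M$ everywhere.

*Step 1: a small potential implies the RIP.* We have $\log(1-y)\ge-\frac{10}9y$ on $[0,\frac1{10}]$. Hence

$$\frac12\sum_j\log R_0(x_j)\succeq-\frac N{18b}\,\Gamma(x).$$

If $\Gamma(x)$ has an eigenvalue below $1/2$, then $\Theta_0(x)>e^{-N/(36b)}$. For $k\ge p$, the sum defining $W_k$ contains $\Theta_0$. Therefore

$$k\ge p\ \text{ and }\ W_k(x)\le1\quad\Longrightarrow\quad\Gamma(x)\succeq\tfrac12I. \tag{12}$$

*Step 2: derivative bounds.* Define $\mathcal D(X)=\sum_a[T_a,[T_a,X]]$. This operator is self-adjoint for the Frobenius product, and its norm is at most $4nt^2$. Equivariance gives $\Delta B(y)=\mathcal D(B(y))$, so $P_\tau B(y)=e^{\tau\mathcal D}B(y)$.

Along $x(s,u)$, the matrix $P_\tau B(x_j)$ is conjugated by $\exp(s\sum_au_{ja}T_a)$. A member of an admissible family has $|u|\le\sqrt2$. Thus all derivatives of $R_\tau(x_j(s,u))$ in $(s,\tau)$ of order at most four have norm at most $\mathrm{poly}$, for $\tau\ge0$. Since $\|I-R_\tau\|\le1/10$, the same holds for $Y=\frac12\sum_j\log R_\tau(x_j(s,u))$. The first four derivatives of $g(x(s,u))$ are also bounded by $\mathrm{poly}$.

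Duhamel's formula and Hölder's inequality for traces give

$$\big|D^i(\operatorname{tr}\exp)(Y)[X_1,\dots,X_i]\big|\le\|X_1\|\cdots\|X_i\|\operatorname{tr}e^Y.$$

Hence the derivatives of $\Theta_\tau(x(s,u))$ of order at most four are bounded by $\mathrm{poly}$ times its value.

*Step 3: one move.* Suppose that $W_k(x^k)\le1$. By (12) and Lemma 4.2, the family used at step $k$ exists, provided $C$ is large enough that $N\ge16b$.

For $\tau\ge\eta$ and $|s|\le s_0$, set

$$\omega_\alpha(s)=\Theta_{\tau-s^2/(2Nn)}\big(x^k(s,u^\alpha)\big).$$

Then $\omega_\alpha(0)=\Theta_\tau(x^k)$, and $\omega_\alpha(\pm s_0)$ are the values of $\Theta_{\tau-\eta}$ at the candidate configurations. Lemma 4.3 gives

$$\sum_\alpha\omega_\alpha''(0)=\sum_\alpha\partial^2_{u^\alpha}\Theta_\tau-\partial_\tau\Theta_\tau\le0.$$

For large $c_0$, Step 2 shows that $\omega_\alpha(s)\le2\omega_\alpha(0)$ on $[-s_0,s_0]$. Odd Taylor terms cancel when we average over both signs. The average of $\Theta_{\tau-\eta}$ over the $2Nn$ candidates is therefore at most

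$$(1+\mathrm{poly}\cdot s_0^4)\,\Theta_\tau(x^k).$$

For $k\ge p$, apply the same expansion to

$$s\mapsto\frac1{8M}\exp\Big(2(k-p)\eta+\frac{s^2}{Nn}\Big)\,g\big(x^k(s,u^\alpha)\big).$$

The sum over $\alpha$ of its second derivatives at $0$ is nonpositive, by Lemma 4.2. Thus the average of $G_{k+1}$ is at most $G_k(x^k)+\mathrm{poly}\cdot s_0^4$. For $k<p$, we simply have $G_{k+1}\le1/8=G_k$.

The best candidate does at least as well as the average, and any term dropped from the sum defining $W_k$ is nonnegative. Hence

$$W_{k+1}(x^{k+1})\le W_k(x^k)+\mathrm{poly}\cdot s_0^4\le W_k(x^k)+\mathrm{poly}/p^2.$$

We now fix $c_0$ large enough that the last term is at most $1/(8p)$.

*Step 4: the initial potential.* The entries of $B$ are polynomials of degree at most $2t$. Write $B=I+\sum_{l=1}^{2t}B_l$ for their expansion in spherical harmonics. At each point, the summands lie in distinct eigenspaces of $\mathcal D$, with eigenvalues $0$ and $-l(l+d-1)$. They are therefore orthogonal for the Frobenius product. For $\tau\ge\tau_*$,

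$$\|P_\tau B(y)-I\|\le e^{-\tau}\|B(y)\|_{\mathrm F}\le e^{-\tau}M\le1/10.$$

Thus $\log R_\tau\preceq-(0.09/b)I$, and $\Theta_\tau\le Me^{-0.045N/b}$ at every configuration. Since $0.045-1/36>1/60$,

$$W_0(x^0)\le\frac18+(p+1)Me^{-N/(60b)}.$$

We have $p\le\big((N/b)M^2\big)^{c_0}$. Hence $W_0(x^0)\le1/4$ whenever $N/b\ge C\log M$, for a large absolute constant $C$.

*Step 5: arrival in the basin.* By induction, $W_k(x^k)\le1/2$ for all $k\le2p$, so every step is defined. At the last step, (12) gives $\Gamma(x^{2p})\succeq\frac12I$. The bound $G_{2p}(x^{2p})\le1$ gives

$$\sqrt{g(x^{2p})}\le\sqrt{8M}\,e^{-\tau_*}\le\frac{\sqrt8}{400\,tM^{3/2}}\le\frac1{96\,t\,b^{3/2}}.$$

Lemma 4.1 and Corollary 2.3 now show that the final descent computes a design.

*Step 6: running time.* There are $\binom{d+1+t}{t}\le(t+1)(M+1)$ monomials of degree at most $t$, and their spherical moments are explicit rational numbers. Exact linear algebra gives an orthogonal basis of $V$ in polynomial time. This yields $\Psi$ and the $T_a$ to any prescribed polynomial number of bits.

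Each of the $2p$ steps requires polynomially many matrix products, exponentials, logarithms, square roots and inverses, all in polynomial dimension. The arguments of the exponentials have norm at most $\mathrm{poly}$. The matrices $R_\tau$, $\Gamma$ and $Z$, and the map $\mathcal T$, have polynomially bounded norms and inverse norms. All these operations can therefore be carried out to any prescribed polynomial number of bits in polynomial time.

By Step 2, such precision suffices to ensure that rounding the candidates and comparing approximate values of $W_{k+1}$ costs at most $1/(8p)$ per step. We then have $W_k(x^k)\le3/4$ throughout, which is enough for Steps 3 and 5. The cost of the final descent is bounded by Corollary 2.3. ∎
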